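\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\dv}{\,\mathrm{dvol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sm}{\mathbb{S}^m}
\newcommand{\Lb}{\underline{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}

\title[The Penrose inequality for null shells]
{The Penrose inequality for null shells in Minkowski and anti-de Sitter spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Gibbons-Penrose inequality, the spacetime form of the Minkowski inequality proposed by Penrose in 1973, for arbitrary cross sections of convex null hypersurfaces of Minkowski spacetime in all dimensions. We also prove its sharp counterpart with negative cosmological constant: for every area when the conformal infinity is a flat torus, and for area radius at least the anti-de Sitter radius when it is a sphere. The equality cases are determined.
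\end{abstract}
\maketitle

\section{Introduction}

A closed convex hypersurface $\Sigma\subset\mathbb{R}^{m+1}$, $m\geq 2$, satisfies Minkowski's inequality
\begin{equation}\label{minkowski}
\int_\Sigma H\dv_\Sigma\geq m|\Sm|^{\frac1m}|\Sigma|^{\frac{m-1}{m}},
\end{equation}
with equality only for round spheres. Guan and Li \cite{GuanLi} replaced convexity by star-shapedness and mean convexity, and for $m=2$ the inequality, with $|H|$ in place of $H$, is now known for all closed embedded surfaces \cite{LiLi}. There are also versions in static manifolds, where $H$ is weighted by the static potential $\phi$. They are due to Brendle, Hung and Wang \cite{BHW} in the anti-de Sitter-Schwarzschild manifold, to de Lima and Gir\~ao \cite{dLG} in hyperbolic space, and to Ge, Wang, Wu and Xia \cite{GWWX} in Kottler manifolds. Alaee and Hung \cite{AH} found one for tori in the Horowitz-Myers geon, in connection with the energy conjecture later treated in \cite{BH}. In all of these results $\Sigma$ lies in a time slice.

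These inequalities are expected because they test the relation between mass and area in gravitational collapse, and that test does not single out a time slice. In 1973, Penrose \cite{Penrose} considered a convex shell of null dust falling in from infinity, with flat interior. For \emph{any} cross section $\Sigma$ of the shell, the density can be chosen so that $\Sigma$ is marginally trapped. Cosmic censorship then predicts a lower bound for the energy of the shell in terms of $|\Sigma|$. This prediction is a statement about submanifolds of codimension two in Minkowski spacetime, known as the \emph{Gibbons-Penrose inequality}. When $\Sigma$ lies in a time slice it is \eqref{minkowski}, as Gibbons observed. When the shell is a light cone it is a Sobolev inequality on the sphere, proved by Tod \cite{Tod}. A general proof was proposed in \cite{Gibbons}, but it contains an error, see \cite{Mars}. Further classes of surfaces were treated by Mars and Soria \cite{MS1,MS2} and by Brendle and Wang \cite{BW}. To our knowledge, the general case has remained open, even for $m=2$.

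In this paper we prove the Gibbons-Penrose inequality and study its analogue for negative cosmological constant. We work in the static vacuum spacetimes
\begin{equation}\label{metric}
\bar g=-\phi^2dt^2+\phi^{-2}dr^2+r^2g_N,\qquad \phi^2=\eps+\delta r^2,
\end{equation}
where $N$ has dimension $m\geq2$ and one of the following holds.
\begin{itemize}
\item[(M)] $\eps=1$, $\delta=0$, and $N$ is the unit sphere: Minkowski spacetime.
\item[(A)] $\eps=1$, $\delta=1$, and $N$ is the unit sphere: anti-de Sitter spacetime.
\item[(T)] $\eps=0$, $\delta=1$, and $N$ is a flat torus: toroidal anti-de Sitter spacetime, to which the Horowitz-Myers spacetime is asymptotic.
\end{itemize}
In cases (M) and (A) the axis $r=0$ is included.

Let $\Sigma$ be a closed connected spacelike immersed submanifold of dimension $m$. Let $L,\Lb$ be future directed null normal fields with $\bar g(L,\Lb)=-2$. We write $\chi(a,b)=\bar g(\bar\nabla_aL,b)$ for the second fundamental form in the direction $L$, and $\theta$ for its trace.

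\begin{definition}
We call $\Sigma$ \emph{null convex} if $\chi$ is positive definite. In case (T) we require in addition that $dr(L)>0$ and that the projection $\Sigma\to N$ has degree $\pm1$.
\end{definition}

The light rays issuing from such a $\Sigma$ in the direction $L$ reach infinity without focal points. After reversing time they form Penrose's shell, whose energy is a fixed multiple of
\begin{equation}\label{def:Q}
Q(\Sigma):=-\int_\Sigma\theta\,\bar g(\Lb,\partial_t)\dv_\Sigma .
\end{equation}
This quantity does not depend on the scaling of $L$. Since $\partial_t$ is a Killing field, it also equals $\int_\Sigma\underline\theta\,\bar g(L,\partial_t)\dv_\Sigma$, where $\underline\theta$ is the expansion of $\Lb$. If $\Sigma$ lies in a slice $\{t=\text{constant}\}$, then $Q(\Sigma)=\int_\Sigma\phi H\dv_\Sigma$. Our results are the following.

\begin{theorem}\label{thm:flat}
Let $\Sigma$ be null convex in Minkowski spacetime of dimension $m+2\geq4$. Then
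\begin{equation}\label{GP}
Q(\Sigma)\geq m|\Sm|^{\frac1m}|\Sigma|^{\frac{m-1}{m}},
\end{equation}
with equality if and only if $\Sigma$ is a round sphere in a slice $\{t=\textup{constant}\}$. More precisely, if $\bar g(L,\partial_t)=-1$ and $Dt$ is the gradient of $t$ on $\Sigma$, then
\begin{equation}\label{GPsharp}
Q(\Sigma)\geq\int_\Sigma\Big(\theta+\frac34\big(\theta|Dt|^2-\chi(Dt,Dt)\big)\Big)\dv_\Sigma\geq m|\Sm|^{\frac1m}|\Sigma|^{\frac{m-1}{m}}.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:ads}
Let $\Sigma$ be null convex in the spacetime \textup{(A)} or \textup{(T)}, and define $R>0$ by $|\Sigma|=|N|R^m$. In case \textup{(A)} assume $R\geq1$. Then
\begin{equation}\label{GPads}
Q(\Sigma)\geq m|N|\left(R^{m+1}+\eps R^{m-1}\right),
\end{equation}
with equality if and only if $\Sigma$ is a coordinate sphere or torus $\{t=\textup{constant},\ r=R\}$.
\end{theorem}

In a time slice, \eqref{GPads} is an inequality of \cite{dLG,GWWX}.

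\begin{remark}
Inequality \eqref{GP} extends to weakly convex shells. Let $\Sigma_0\subset\{t=t_0\}$ be a smooth closed convex hypersurface with outer normal $\nu$ and principal curvatures $\kappa_i\geq0$. A cross section of its shell has the form $\{(t_0-s(y),\,y-s(y)\nu(y)):y\in\Sigma_0\}$, where $s$ is smooth and $1-s\kappa_i>0$. It suffices to approximate $\Sigma_0$ smoothly by hypersurfaces with positive principal curvatures. Also, \eqref{GP} holds in every Lorentz frame. Hence the vector $\int_\Sigma\theta\Lb\dv_\Sigma$ is future timelike, and its length is at least the right side of \eqref{GP}.
\end{remark}

\begin{remark}
We do not prove \eqref{GPads} in case (A) when $R<1$. In that range our argument gives only $Q(\Sigma)\geq2m|\Sigma|$. We also do not treat backgrounds with nonzero mass, such as the Schwarzschild spacetime considered in \cite{BW}.
\end{remark}

\begin{remark}
A proof of the Penrose inequality for asymptotically flat initial data was recently announced in \cite{OAI1}, and one for three-dimensional maximal asymptotically hyperbolic data in \cite{OAI2}. These concern the least area enclosing a trapped boundary in a smooth spacelike slice. An approximation argument may lead from \cite{OAI1} to \eqref{GP} when the shell has non-negative density, that is, when $\underline\theta\leq0$, but we do not know of one. Our proofs are independent of these works and need no sign condition on $\underline\theta$.
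\end{remark}

No geometric flow is used. We describe $\Sigma$ by a support function on the space of its light rays, as in \cite{MS1}. Theorem \ref{thm:flat} is then proved by the Alexandrov-Bakelman-Pucci method in the form developed by Cabr\'e \cite{Cabre1,Cabre2} and Brendle \cite{Brendle}. Related uses of transport maps against cofactor and Newton tensors appear in \cite{CW,Serre}. Here the method is run on the sphere of null directions. The cofactor tensor fails to be divergence free when $\Sigma$ is not in a time slice, and the curvature of that sphere absorbs the error. For Theorem \ref{thm:ads} we construct an explicit vector field whose divergence compares $Q$ with the area and the solid angle.

The paper is organized as follows. Section \ref{sec:geometry} contains the parametrization of $\Sigma$ and a divergence identity. Theorem \ref{thm:flat} is proved in Section \ref{sec:flat}, and Theorem \ref{thm:ads} in Section \ref{sec:ads}. The computations behind the parametrization are in Appendix \ref{sec:app}.

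\section{Geometry of null convex submanifolds}\label{sec:geometry}

We write $a\cdot b$, $\nabla$ and $\Div$ for the metric, connection and divergence of $(N,g_N)$. A point of $N$ is denoted by $\xi$, and is regarded as a unit vector of $\mathbb{R}^{m+1}$ when $\eps=1$. Given smooth functions $h,\rho$ on $N$ with $\delta|\nabla h|^2<1$, put
\begin{equation}\label{def:data}
\begin{gathered}
E=(1-\delta|\nabla h|^2)^{-1/2},\qquad P=E\nabla h,\qquad u=|P|,\qquad \gamma=g_N-\delta\,dh\otimes dh,\\
W=\rho I+\nabla P,\qquad \eta=d\rho-\eps E\,dh .
\end{gathered}
\end{equation}
Then $E^2=1+\delta u^2$ and $\det\gamma=E^{-2}\det g_N$. Since $\gamma(\nabla_aP,b)=E\,\nabla^2h(a,b)$, the endomorphism $W$ is self-adjoint with respect to $\gamma$. The next lemma is proved in Appendix \ref{sec:app}.

\begin{lemma}\label{lem:param}
Let $\Sigma$ be null convex. There are functions $h,\rho$ as above, a parametrization $F$ of $\Sigma$ by $N$, and a scaling of $L$ with the following properties.
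\begin{enumerate}
\item The induced metric is $\gamma(Wa,Wb)$, and $\chi(a,b)=\gamma(a,Wb)$. In particular $W$ is positive definite with respect to $\gamma$.
\item $\bar g(\partial_t,L)=-E$ and $\bar g(\partial_t,dF(a))=\delta\rho\,dh(Wa)-E\eta(a)$.
\item $r^2=\rho^2+\eps u^2$ along $\Sigma$, and $\rho>0$ if $\eps=0$.
\item If $h$ and $\rho$ are constant, then $t$ and $r$ are constant on $\Sigma$.
\end{enumerate}
\end{lemma}

We set
\begin{equation}\label{def:S}
S=W^{-1},\qquad T=\theta I-S,\qquad \sigma=\eta\circ S,\qquad v=\delta\rho\,dh-E\sigma .
\end{equation}
Under the isometry $dF(a)\mapsto Wa$ from $T\Sigma$ to $(TN,\gamma)$, the form $\chi$ corresponds to $S$, and the tangential part of $\partial_t$ corresponds to the one-form $v$. Thus $\theta=\tr S$, and since $m\geq2$,
\begin{equation}\label{Tbounds}
0<T<\theta I\quad\text{with respect to }\gamma .
\end{equation}
Computing the length of the normal part of $\partial_t$ gives $\bar g(\partial_t,L)\,\bar g(\partial_t,\Lb)=\phi^2+|v|_\gamma^2$. Therefore
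\begin{equation}\label{QandArea}
Q(\Sigma)=\int_N\frac{\theta\,(\phi^2+|v|_\gamma^2)}{E^2}\det W\dv_N,\qquad |\Sigma|=\int_N\frac{\det W}{E}\dv_N .
\end{equation}

\begin{lemma}\label{lem:div}
For every vector field $Y$ on $N$,
\begin{equation}\label{div}
\Div(\det W\;SY)=\det W\,\big(\tr(S\nabla Y)+\sigma(TY)\big).
\end{equation}
\end{lemma}

\begin{proof}
As $N$ has constant curvature $\eps$, the Ricci identity for $P$ gives
\[
(\nabla_aW)b-(\nabla_bW)a=\eta(a)b-\eta(b)a .
\]
Let $X=SY$. Differentiating $Y=WX$, we get
\[
\nabla_aY=(\nabla_XW)a+\eta(a)X-\eta(X)a+W\nabla_aX .
\]
Apply $S$ and take the trace in $a$. The result is
\[
\tr(S\nabla Y)=X(\log\det W)+\eta(SX)-\theta\,\eta(X)+\Div X .
\]
Since $\theta\,\eta(X)-\eta(SX)=\sigma(TY)$, this is \eqref{div}.
\end{proof}

\section{Minkowski spacetime}\label{sec:flat}

In this section we are in case (M), so $E=\phi=1$ and $\gamma=g_N$ is the round metric. We identify $\sigma$ with a vector field. By Lemma \ref{lem:param} it corresponds to $Dt$. Define
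\[
q=\theta+\frac34\,T\sigma\cdot\sigma,\qquad c=\frac1{|\Sigma|}\int_{\Sm}q\det W\dv_N .
\]
The middle term of \eqref{GPsharp} is $c|\Sigma|$. By the choice of $c$, the linear elliptic equation
\begin{equation}\label{pde}
\Div(\det W\;S\nabla w)=(c-q)\det W
\end{equation}
has a smooth solution $w$ on $\Sm$.

Write $\nabla w=\alpha e$, where $\alpha=|\nabla w|$ and $|e|=1$. Where $\alpha<\pi$, let
\[
\cH=I-(1-\alpha\cot\alpha)(I-e\otimes e),
\]
with $\cH=I$ if $\alpha=0$. Finally, put
\[
\Phi(\xi)=\exp_\xi(\nabla w(\xi)),\qquad \Gamma=\{\xi\in\Sm:\ \alpha<\pi,\ \nabla^2w+\cH\geq0\}.
\]
The theorem follows from two lemmas.

\begin{lemma}\label{lem:onto}
$\Phi(\Gamma)=\Sm$.
\end{lemma}

\begin{lemma}\label{lem:jac}
On $\Gamma$ we have $|\det d\Phi|\leq(c/m)^m\det W$. At a point of equality, $\nabla w=0$ and $S(\nabla^2w+I)=(c/m)I$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
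By the area formula and Lemmas \ref{lem:onto} and \ref{lem:jac},
\begin{equation}\label{chain}
|\Sm|\leq\int_\Gamma|\det d\Phi|\dv_N\leq\Big(\frac cm\Big)^m\int_{\Sm}\det W\dv_N=\Big(\frac cm\Big)^m|\Sigma| .
\end{equation}
This is the second inequality in \eqref{GPsharp}. By \eqref{Tbounds} and \eqref{QandArea},
\[
Q(\Sigma)-c|\Sigma|\geq\frac14\int_\Sigma\theta|Dt|^2\dv_\Sigma\geq0,
\]
which is the first.

Suppose that equality holds in \eqref{GP}. Then $t$ is constant on $\Sigma$, and equality holds throughout \eqref{chain}. So $\Gamma$ has full measure, and equality holds in Lemma \ref{lem:jac} almost everywhere. It follows that $w$ is constant and $S=(c/m)I$. Hence $\Sigma$ is a closed umbilic hypersurface of a time slice, that is, a round sphere. Conversely, such spheres give equality.
\end{proof}

It remains to prove the lemmas.

\begin{proof}[Proof of Lemma \ref{lem:onto}]
Fix $X\in\Sm$, and let $\xi$ be a minimum point of $w+\frac12d(\cdot,X)^2$. The function $\frac12d(\cdot,X)^2$ has one-sided derivative $-\pi$ in every unit direction at $-X$, while $w$ is smooth. Hence $\xi\neq-X$, and both terms are smooth near $\xi$. The vanishing of the gradient gives $\Phi(\xi)=X$ and $\alpha=d(\xi,X)<\pi$. The Hessian of $\frac12d(\cdot,X)^2$ at $\xi$ is $\cH$, so the second derivative test gives $\xi\in\Gamma$.
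\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:jac}]
Let $B=\nabla^2w+\cH$. The vector $d\Phi(a)$ is the value at time $1$ of the Jacobi field along $s\mapsto\exp_\xi(s\nabla w)$ with initial value $a$ and initial derivative $\nabla_a\nabla w$. In a parallel frame, its component along $e$ is that of $Ba$, and its component orthogonal to $e$ is $\frac{\sin\alpha}{\alpha}$ times that of $Ba$. Thus, as in \cite{CMS},
\begin{equation}\label{jacobi}
|\det d\Phi|=\Big(\frac{\sin\alpha}{\alpha}\Big)^{m-1}\det B\quad\text{on }\Gamma .
\end{equation}
By \eqref{pde} and Lemma \ref{lem:div},
\[
\tr(S\nabla^2w)=c-\theta-\frac34\,T\sigma\cdot\sigma-T\sigma\cdot\nabla w .
\]
We use the elementary inequality
\begin{equation}\label{cot}
1-\alpha\cot\alpha\geq\frac{\alpha^2}{3}\qquad(0\leq\alpha<\pi),
\end{equation}
which holds because the Taylor coefficients of the left side are non-negative. Since $T>0$, it gives
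\[
\tr(S\cH)=\theta-(1-\alpha\cot\alpha)\,Te\cdot e\leq\theta-\frac13\,T\nabla w\cdot\nabla w .
\]
Adding the two traces, we obtain
\[
\tr(SB)\leq c-\frac13\,T\Big(\nabla w+\frac32\sigma\Big)\cdot\Big(\nabla w+\frac32\sigma\Big)\leq c .
\]
On $\Gamma$ the eigenvalues of $SB$ are non-negative. The arithmetic-geometric mean inequality therefore gives $\det B\leq(c/m)^m\det W$, and the estimate follows from \eqref{jacobi}. Equality forces $\alpha=0$, and forces all eigenvalues of the diagonalizable matrix $SB$ to equal $c/m$.
\end{proof}

\section{Negative cosmological constant}\label{sec:ads}

In this section we are in case (A) or (T). Fix $R>0$ with $R^2\geq\eps$, for now unrelated to $|\Sigma|$, and set
\[
\lambda=(m+1)R+\eps\,\frac{m-1}{R},\qquad G=R^{m+1}-\eps R^{m-1}\geq0 .
\]
We will show that
\begin{equation}\label{linear}
Q(\Sigma)\geq\lambda|\Sigma|-G|N| .
\end{equation}
If $G=0$, which happens only in case (A) with $R=1$, all terms containing the factor $G$ are to be omitted.

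We regard $E=\sqrt{1+u^2}$, $r=\sqrt{\rho^2+\eps u^2}$ and $\phi=\sqrt{\rho^2+\eps E^2}$ as functions of two variables $(\rho,u)$. Here $u\geq0$, and $\rho>0$ if $\eps=0$. Define
\begin{equation}\label{def:mu}
\mu(\rho,u)=\lambda\int_0^1\frac{s^{m-1}\,ds}{\sqrt{1+s^2u^2}}-G\int_\rho^\infty\frac{ds}{(s^2+\eps u^2)^{\frac{m+1}{2}}} .
\end{equation}
This function is continuous with values in $[-\infty,\infty)$. It equals $-\infty$ exactly when $G>0$, $u=0$ and $\rho\leq0$, and elsewhere it is a smooth function of $(\rho,u^2)$. The first integral in \eqref{def:mu} equals $u^{-m}\int_0^us^{m-1}(1+s^2)^{-1/2}ds$, and the second is homogeneous of degree $-m$. Hence
\begin{equation}\label{mu:eq}
\mu_\rho=\frac{G}{r^{m+1}},\qquad m\mu+u\mu_u=\frac\lambda E-\frac{G\rho}{r^{m+1}} .
\end{equation}
Evaluating on the data \eqref{def:data} of $\Sigma$, we also view $\mu$ as a function on $N$.

For a function $f$ on $N$, define a map to $N$ by
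\[
\Xi[f]=\frac{f\xi+P}{|f\xi+P|}\quad(\eps=1),\qquad \Xi[f]=\xi+\frac Pf\quad(\eps=0),
\]
wherever the denominator is nonzero. Geometrically, $\Xi[f]$ is the projection to $N$ of the cross section of the shell obtained by replacing $\rho$ with $f$. We write $\Jac$ for the signed Jacobian. The two main steps are as follows.

\begin{lemma}\label{lem:outer}
On the open set $\{\mu>0\}\subset N$,
\[
\frac{\theta\,(\phi^2+|v|_\gamma^2)}{E^2}\det W+\Div\big(\det W\;S(\mu P)\big)\geq\lambda\,\frac{\det W}{E}-G\Jac\Xi[\rho].
\]
The inequality is strict unless $u=0$ and $\rho=R$.
\end{lemma}

\begin{lemma}\label{lem:inner}
Suppose $G>0$. There is a Lipschitz map $\Xi:N\to N$ of degree one which agrees with $\Xi[\rho]$ on $\{\mu>0\}$ and satisfies
\[
G\Jac\Xi\geq\lambda\,\frac{\det W}{E}\quad\text{almost everywhere on }\{\mu\leq0\}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:ads}]
The vector field $Y=\max\{\mu,0\}P$ is Lipschitz, and its derivative vanishes almost everywhere on $\{\mu\leq0\}$. That set is empty if $G=0$. By Lemmas \ref{lem:outer} and \ref{lem:inner},
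\begin{equation}\label{pointwise}
\frac{\theta\,(\phi^2+|v|_\gamma^2)}{E^2}\det W+\Div(\det W\;SY)\geq\lambda\,\frac{\det W}{E}-G\Jac\Xi
\end{equation}
almost everywhere on $N$. Integrating, and using \eqref{QandArea} and $\int_N\Jac\Xi\dv_N=|N|$, we obtain \eqref{linear}. Now choose $R$ with $|\Sigma|=|N|R^m$. Since $\lambda R^m-G=m(R^{m+1}+\eps R^{m-1})$, inequality \eqref{GPads} follows.

If equality holds, then it holds almost everywhere in \eqref{pointwise}. Almost everywhere on $\{\mu\leq0\}$ the left side is positive and the right side is not, so this set has measure zero. Lemma \ref{lem:outer} and continuity then give $u\equiv0$ and $\rho\equiv R$. By Lemma \ref{lem:param}, $\Sigma$ is a coordinate sphere or torus. Conversely, such a submanifold has $\phi H=m(R^2+\eps)/R$ and gives equality.
\end{proof}

The rest of the section is devoted to Lemmas \ref{lem:outer} and \ref{lem:inner}. We begin with two facts about functions of real variables. The first is where the hypothesis $R^2\geq\eps$ is essential. Put
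\[
b(r)=\sqrt{\eps+Gr^{1-m}} .
\]
This function is positive and non-increasing, and $b(R)=R$.

\begin{lemma}\label{lem:key}
For all $r>0$,
\begin{equation}\label{key}
\lambda\leq(m-1)\frac{\phi^2}{r}+2b(r).
\end{equation}
\end{lemma}

\begin{proof}
Let $\kappa=1-\eps R^{-2}\in[0,1]$ and $j=\frac{m-1}{2}$. Then
\[
\lambda-(m-1)\frac{\phi^2}{r}=2R-(m-1)\kappa(r-R)-(m-1)\eps\,\frac{(r-R)^2}{rR^2}.
\]
Since $1-j(r/R-1)\leq(R/r)^j$, the right side is at most $2R\big(1-\kappa+\kappa(R/r)^j\big)$. By Jensen's inequality this is at most $2R\big(1-\kappa+\kappa(R/r)^{m-1}\big)^{1/2}=2b(r)$.
\end{proof}

Next, let $\psi=u\mu$ and $\cD=\rho\,\partial_u-\eps u\,\partial_\rho$, and define
\[
\cA=\frac{\phi^2}{E^2}-\cD\psi,\qquad \cB=\frac1{E^2}\Big(\phi^2-\rho\mu-\frac{\psi^2}{4}\Big).
\]

\begin{lemma}\label{lem:AB}
\hfill
\begin{enumerate}
\item Where $\mu=0$, we have $\cD\psi\leq0$.
\item Where $\mu>0$, we have $\cB\geq0$, with equality only at $(\rho,u)=(R,0)$.
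\item Where $\mu>0$, we have $\cA\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $u=0$. Then $\cD\psi=\rho\mu$, which gives (1), and $\cA=\cB=\phi^2-\rho\mu$. If $G=0$, this equals $(\rho-1)^2$. If $G>0$ and $\mu>0$, then $\rho=r>0$, and \eqref{key} gives
\[
m(\phi^2-\rho\mu)=(m-1)\phi^2+r^2+b^2-\lambda r\geq(r-b)^2 .
\]
The last term vanishes only for $r=R$. This settles the case $u=0$.

Now let $u>0$. The functions $r$ and $\phi$ are constant on the orbits of $\cD$. These orbits are $(\rho,u)=(r\cos\vartheta,r\sin\vartheta)$, $0\leq\vartheta<\pi$, if $\eps=1$, and $(\rho,u)=(r,r\vartheta)$, $\vartheta\geq0$, if $\eps=0$. By \eqref{mu:eq},
\begin{equation}\label{ode}
\cD(u^{m-1}\psi)=u^{m-1}k,\qquad k:=\frac{\lambda\rho}{E}-Gr^{1-m}.
\end{equation}
Equivalently,
\begin{equation}\label{Dpsi}
\cD\psi=k-(m-1)\rho\mu .
\end{equation}

\emph{Proof of} (1). Along an orbit, $\rho/E$ is decreasing, and hence so is $k$. By \eqref{ode}, $u^{m-1}\psi=\int_0^\vartheta u^{m-1}k\,d\vartheta$. If this integral vanishes, then $k\leq0$ at its endpoint. So $\cD\psi=k\leq0$ there.

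\emph{Proof of} (2). Suppose $\rho\geq0$. As $\rho^2+\phi^2u^2=r^2E^2$, we can define $\beta\in[0,\pi/2]$ by
\[
\cos\beta=\frac{\rho}{rE},\qquad\sin\beta=\frac{\phi u}{rE}.
\]
Then $\rho/u=\phi\cot\beta$, $\cD\beta=\phi/E^2$, and $\phi^2/E^2=\eps+r^2\cos^2\beta$. Using \eqref{key}, we find
\begin{align*}
k=\lambda r\cos\beta-b^2+\eps&\leq(m-1)\phi^2\cos\beta+2br\cos\beta-b^2+\eps\\
&\leq(m-1)\phi^2\beta\cot\beta+\frac{\phi^2}{E^2}=u^{1-m}\,\cD(u^{m-1}\phi\beta).
\end{align*}
Integrating along the orbit from $\vartheta=0$ gives $\psi\leq\phi\beta$. Where $\psi>0$, it follows from \eqref{cot} that
\[
E^2\cB=\phi^2-\phi\psi\cot\beta-\frac{\psi^2}{4}\geq\phi^2\Big(1-\beta\cot\beta-\frac{\beta^2}{4}\Big)\geq\frac{\phi^2\beta^2}{12}>0 .
\]
Suppose $\rho<0$, so that $\eps=1$. Since $\mu_\rho\geq0$, we have $0<\psi(\rho,u)\leq\psi(0,u)\leq\frac\pi2E$. Hence $E^2\cB\geq E^2(1-\pi^2/16)>0$.

\emph{Proof of} (3). Suppose $\rho\leq0$. The function $s\mapsto s(1+s^2u^2)^{-1/2}$ is increasing, so \eqref{def:mu} gives $\mu\leq\lambda/((m-1)E)$. By \eqref{Dpsi}, $\cD\psi\leq0$, and therefore $\cA>0$.

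For $\rho>0$, consider
\[
Z:=\frac{u^m}{\rho}\,\cA=u^m\Big(\frac{\rho}{E^2}+\frac{b^2}{\rho}-\frac\lambda E+(m-1)\mu\Big),
\]
where $b=b(r)$ and we used \eqref{Dpsi}. Differentiating with the help of \eqref{mu:eq}, we get
\begin{align*}
Z_\rho&=u^m\Big(\frac1{E^2}-\frac{b^2}{\rho^2}\Big),\\
Z_u&=u^{m-1}\Big(\frac{(m-2)\rho}{E^2}+\frac{2\rho}{E^4}+\frac{b^2+(m-1)\eps}{\rho}-\frac{\lambda}{E^3}\Big).
\end{align*}
For fixed $u$, the function $\rho\mapsto\rho/b$ has positive derivative and maps $(0,\infty)$ onto itself. So the equation $\rho=Eb$ has a unique solution $\rho_0(u)$, which is smooth on $[0,\infty)$, and $Z(\cdot,u)$ attains its minimum there. At that point $\phi^2=E^2(b^2+\eps)$ and $b=\rho/E\leq r$. Thus
\[
\frac{d}{du}Z(\rho_0(u),u)=Z_u=\frac{u^{m-1}}{E^3}\Big((m-1)\frac{\phi^2}{b}+2b-\lambda\Big)\geq0
\]
by \eqref{key}. Since $Z(\rho_0(0),0)=0$, we conclude that $Z\geq0$.
\end{proof}

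We now return to $\Sigma$. Write $P=ue$ with $|e|=1$, where $e$ is arbitrary at zeros of $P$, and let $s=Se\cdot e$. Because $\gamma(a,e)=E^{-2}a\cdot e$ for all $a$, we have
\begin{equation}\label{s}
s=E^2\gamma(Se,e)>0,\qquad \theta-s=E^2\gamma(Te,e)>0 .
\end{equation}
By \eqref{def:data}, $d\rho(SP)=\sigma(P)+\eps u^2s$ and, for $u>0$, $du(SP)=u(1-\rho s)$. Consequently,
\begin{equation}\label{dmu}
d\mu(SP)=u\mu_u+\mu_\rho\sigma(P)-s\,(\cD\psi-\rho\mu),
\end{equation}
and this also holds trivially where $u=0$.

We also need the Jacobian of $\Xi[\rho]$. If $\eps=1$, the differential of $\rho\xi+P$ is $a\mapsto\eta(a)\xi+Wa$. If $\eps=0$, the differential of $\xi+P/\rho$ is $a\mapsto\rho^{-1}(Wa-\rho^{-1}\eta(a)P)$. In both cases
\[
\Jac\Xi[\rho]=\frac{\rho-\sigma(P)}{r^{m+1}}\,\det W .
\]
Combining this with \eqref{mu:eq} yields
\begin{equation}\label{free}
\big(m\mu+u\mu_u+\mu_\rho\sigma(P)\big)\det W=\lambda\,\frac{\det W}{E}-G\Jac\Xi[\rho].
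\end{equation}
This identity is the reason for the choice \eqref{def:mu}.

\begin{proof}[Proof of Lemma \ref{lem:outer}]
We apply Lemma \ref{lem:div} to $Y=\mu P$. Since $\nabla P=W-\rho I$, equation \eqref{dmu} gives
\begin{align*}
\tr(S\nabla Y)&=\mu(m-\rho\theta)+d\mu(SP)\\
&=m\mu+u\mu_u+\mu_\rho\sigma(P)-s\,\cD\psi-(\theta-s)\rho\mu .
\end{align*}
From $\sigma=(\rho\,dh-v)/E$ we get
\[
\sigma(TY)=(\theta-s)\,\frac{\rho\mu u^2}{E^2}-\frac\psi E\,v(Te).
\]
By \eqref{Tbounds} and \eqref{s}, $|Te|_\gamma^2\leq\theta\,\gamma(Te,e)=\theta(\theta-s)E^{-2}$. Hence
\[
\frac\psi E\,|v(Te)|\leq\frac1{E^2}\Big(\theta|v|_\gamma^2+(\theta-s)\frac{\psi^2}{4}\Big).
\]
Adding these relations and using $E^2-u^2=1$, we arrive at
\begin{multline*}
\frac{\theta\,(\phi^2+|v|_\gamma^2)}{E^2}+\tr(S\nabla Y)+\sigma(TY)\\
\geq m\mu+u\mu_u+\mu_\rho\sigma(P)+s\,\cA+(\theta-s)\,\cB .
\end{multline*}
Multiply by $\det W$. The assertion follows from \eqref{free}, \eqref{s} and Lemma \ref{lem:AB}.
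\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:inner}]
The idea is to slide the part of $\Sigma$ where $\mu\leq0$ outward along its light rays until $\mu=0$.

Where it is finite, $\mu$ has positive derivative in $\rho$, and $\mu>0$ for large $\rho$. So near any point of $\{\mu\leq0\}$ the equation $\mu(f,u)=0$ defines a smooth function $f$ on $N$. Moreover, $f\geq\rho$ exactly where $\mu\leq0$. Define $\tilde\rho=\rho$ on $\{\mu>0\}$ and $\tilde\rho=f$ on $\{\mu\leq0\}$. Locally $\tilde\rho$ equals either $\rho$ or $\max\{\rho,f\}$, so it is Lipschitz. Since $\mu(\tilde\rho,u)\geq0$, we have $\tilde\rho>0$ wherever $P=0$. If $\eps=0$, then $\tilde\rho>0$ everywhere. Therefore $\Xi:=\Xi[\tilde\rho]$ is a well defined Lipschitz map. The maps $\Xi[\tilde\rho+\tau]$, $0\leq\tau\leq\infty$, give a homotopy to the identity, so $\Xi$ has degree one.

Almost everywhere on $\{\mu\leq0\}$ we have $\Jac\Xi=\Jac\Xi[f]$. On this set $W_f:=W+(f-\rho)I$ is $\gamma$-self-adjoint and $W_f\geq W>0$. Formulas \eqref{s}, \eqref{dmu} and \eqref{free} therefore apply with $f$ in place of $\rho$. We mark the corresponding quantities with the index $f$. As $\mu(f,u)$ vanishes identically, \eqref{dmu} becomes
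\[
u\mu_u+\mu_\rho\sigma_f(P)=s_f\,\cD\psi ,
\]
where $\mu_u$, $\mu_\rho$ and $\cD\psi$ are evaluated at $(f,u)$. The right side is non-positive by Lemma \ref{lem:AB}(1). Now \eqref{free} gives
\[
G\Jac\Xi[f]\geq\lambda\,\frac{\det W_f}{E}\geq\lambda\,\frac{\det W}{E}. \qedhere
\]
\end{proof}

\appendix
\section{Parametrization by light rays}\label{sec:app}

We prove Lemma \ref{lem:param}. In each case we assign to a point of $\Sigma$ the point $\xi\in N$ at which its light ray reaches infinity. We show that $\xi:\Sigma\to N$ is a diffeomorphism and take $F$ to be its inverse. Parts (3) and (4) can be read off from the formulas for $F$.

\subsection*{Case (M)}
Use coordinates $(t,y)\in\mathbb{R}\times\mathbb{R}^{m+1}$, and scale $L$ so that $L=(1,\xi)$. If $d\xi(a)=0$, then $\chi(a,a)=0$, so $a=0$. Thus $\xi:\Sigma\to\Sm$ is a covering map, and hence a diffeomorphism. Put $\rho=y\cdot\xi$ and $h=\rho-t$. Since $L$ is normal to $\Sigma$, we have $dh=y\cdot d\xi$. So
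\[
F=(\rho-h,\ \rho\xi+P),\qquad P=\nabla h .
\]
Differentiating gives $dF(a)=\eta(a)L+(0,Wa)$ and $dL(a)=(0,a)$, which proves (1) and (2).

\subsection*{Case (A)}
The spacetime is the universal cover of the quadric $\{|y|^2-|z|^2=-1\}$ in $\mathbb{C}\times\mathbb{R}^{m+1}$, with the bilinear form $\langle\ ,\ \rangle$ associated with $|y|^2-|z|^2$. Here $z=\phi e^{it}$, $r=|y|$, and $\partial_t=(iz,0)$. Scale $L$ so that $L=(e^{-ih},\xi)$ with $|\xi|=1$, where $h$ is locally defined. Write the position vector $\mathbf{x}=(z,y)$ of $\Sigma$ with $y=\rho\xi+P$ and $P\perp\xi$. The conditions $\langle\mathbf{x},L\rangle=0$ and $\langle\mathbf{x},\mathbf{x}\rangle=-1$ give
\[
\mathbf{x}=\big(e^{-ih}(\rho-iE),\ \rho\xi+P\big),\qquad E^2=1+|P|^2 .
\]
We have $\langle\partial_t,L\rangle=-E$, so $E>0$. Since $L$ is normal to $\Sigma$, also $\langle\mathbf{x},dL\rangle=0$, which reads $E\,dh=P\cdot d\xi$. Thus $d\xi(a)=0$ implies $dL(a)=0$ and $\chi(a,a)=0$. As before, $\xi$ is a diffeomorphism onto $\Sm$. Then $h$ is globally defined and $P=E\nabla h$. For $a\in T_\xi\Sm$ let
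\[
\iota(a)=dL(a)=(-ie^{-ih}dh(a),\ a).
\]
We have $\langle\iota(a),L\rangle=0$, $\langle\iota(a),\iota(b)\rangle=\gamma(a,b)$ and $\langle\partial_t,\iota(a)\rangle=\rho\,dh(a)$. Using $dE(a)=dh(\nabla_aP)$, we compute
\[
d\mathbf{x}(a)=\eta(a)L+\iota(Wa).
\]
This proves (1) and (2).

\subsection*{Case (T)}
Here $\bar g=r^2(-dt^2+|dx|^2)+r^{-2}dr^2$, where $x\in N$. Scale $L$ so that $dr(L)=1$, and let $\rho=r|_\Sigma$. In the coordinates $(t,x,r)$, the null geodesic tangent to $L$ is
\[
\Psi(\cdot,s)=\Big(-h-\frac Es,\ \xi+\frac Ps,\ s\Big),\qquad E=\sqrt{1+|P|^2},
\]
for suitable maps $h$, $\xi$, $P$ from $\Sigma$ to $\mathbb{R}$, $N$, $\mathbb{R}^m$. The submanifold $\Sigma$ is given by $s=\rho$, and $L=\partial_s\Psi$ there. For $a\in T\Sigma$, let $J(s)$ be the derivative of $\Psi(\cdot,s)$ in the direction $a$. The corresponding tangent vector of $\Sigma$ is $J(\rho)+d\rho(a)L$. One computes
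\[
\bar g(\partial_s\Psi,J)=E\,dh(a)-P\cdot d\xi(a),
\]
and this vanishes because $L$ is normal. Put $p=P/E$ and $V=s\,d\xi(a)+dP(a)$. Then $J=s^{-1}(-p\cdot V,\,V,\,0)$, so that
\[
\bar g(J,J)=|V|^2-(p\cdot V)^2,\qquad \bar g(\partial_t,J)=s\,p\cdot V,\qquad \bar g(\partial_t,L)=-E .
\]
Moreover,
\[
\chi(a,a)=\tfrac12\,\partial_s\,\bar g(J,J)\big|_{s=\rho}=d\xi(a)\cdot V-(p\cdot d\xi(a))(p\cdot V),
\]
with $V$ evaluated at $s=\rho$. Hence $d\xi$ is injective, and $\xi:\Sigma\to N$ is a covering map. It is homotopic to the projection $\xi+P/\rho$, which has degree $\pm1$, so it is a diffeomorphism. After identifying $\Sigma$ with $N$ we have $p=\nabla h$, and $V=Wa$ at $s=\rho$. The last two displays now give (1) and (2). \qed

\begin{thebibliography}{99}

\bibitem{AH} A. Alaee and P.-K. Hung, \textit{A Minkowski inequality for Horowitz-Myers geon}, arXiv:2103.07421.

\bibitem{Brendle} S. Brendle, \textit{The isoperimetric inequality for a minimal submanifold in Euclidean space}, J. Amer. Math. Soc. \textbf{34} (2021), 595--603.

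\bibitem{BH} S. Brendle and P.-K. Hung, \textit{Systolic inequalities and the Horowitz-Myers conjecture}, arXiv:2406.04283.

\bibitem{BHW} S. Brendle, P.-K. Hung, and M.-T. Wang, \textit{A Minkowski inequality for hypersurfaces in the anti-de Sitter-Schwarzschild manifold}, Comm. Pure Appl. Math. \textbf{69} (2016), 124--144.

\bibitem{BW} S. Brendle and M.-T. Wang, \textit{A Gibbons-Penrose inequality for surfaces in Schwarzschild spacetime}, Comm. Math. Phys. \textbf{330} (2014), 33--43.

\bibitem{Cabre1} X. Cabr\'e, \textit{Nondivergent elliptic equations on manifolds with nonnegative curvature}, Comm. Pure Appl. Math. \textbf{50} (1997), 623--665.

\bibitem{Cabre2} X. Cabr\'e, \textit{Elliptic PDE's in probability and geometry: symmetry and regularity of solutions}, Discrete Contin. Dyn. Syst. \textbf{20} (2008), 425--457.

\bibitem{CW} S.-Y. A. Chang and Y. Wang, \textit{Inequalities for quermassintegrals on $k$-convex domains}, Adv. Math. \textbf{248} (2013), 335--377.

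\bibitem{CMS} D. Cordero-Erausquin, R. J. McCann, and M. Schmuckenschl\"ager, \textit{A Riemannian interpolation inequality \`a la Borell, Brascamp and Lieb}, Invent. Math. \textbf{146} (2001), 219--257.

\bibitem{dLG} L. L. de Lima and F. Gir\~ao, \textit{An Alexandrov-Fenchel-type inequality in hyperbolic space with an application to a Penrose inequality}, Ann. Henri Poincar\'e \textbf{17} (2016), 979--1002.

\bibitem{GWWX} Y. Ge, G. Wang, J. Wu, and C. Xia, \textit{A Penrose inequality for graphs over Kottler space}, Calc. Var. Partial Differential Equations \textbf{52} (2015), 755--782.

\bibitem{Gibbons} G. W. Gibbons, \textit{Collapsing shells and the isoperimetric inequality for black holes}, Class. Quantum Grav. \textbf{14} (1997), 2905--2915.

\bibitem{GuanLi} P. Guan and J. Li, \textit{The quermassintegral inequalities for $k$-convex starshaped domains}, Adv. Math. \textbf{221} (2009), 1725--1732.

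\bibitem{LiLi} J. Li and X. Li, \textit{Minkowski inequality for surfaces}, arXiv:2612.06212.

\bibitem{Mars} M. Mars, \textit{Present status of the Penrose inequality}, Class. Quantum Grav. \textbf{26} (2009), 193001.

\bibitem{MS1} M. Mars and A. Soria, \textit{On the Penrose inequality for dust null shells in the Minkowski spacetime of arbitrary dimension}, Class. Quantum Grav. \textbf{29} (2012), 135005.

\bibitem{MS2} M. Mars and A. Soria, \textit{Geometry of normal graphs in Euclidean space and applications to the Penrose inequality in Minkowski}, Ann. Henri Poincar\'e \textbf{15} (2014), 1903--1918.

\bibitem{OAI1} OpenAI, \textit{The spacetime Penrose inequality and enclosing area}, preprint (2026), github.com/openai/math.

\bibitem{OAI2} OpenAI, \textit{The Penrose inequality for maximal asymptotically hyperbolic initial data}, preprint (2026), github.com/openai/math.

\bibitem{Penrose} R. Penrose, \textit{Naked singularities}, Ann. New York Acad. Sci. \textbf{224} (1973), 125--134.

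\bibitem{Serre} D. Serre, \textit{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35} (2018), 1209--1234.

\bibitem{Tod} K. P. Tod, \textit{Penrose's quasi-local mass and the isoperimetric inequality for static black holes}, Class. Quantum Grav. \textbf{2} (1985), L65--L68.

\end{thebibliography}
\end{document}
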